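\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\brac}[1]{\left( #1\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{A short proof of the density theorem for unit fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Bloom's theorem that every set of positive upper density has a finite subset whose reciprocals sum to $1$. The same argument finds such a subset in any $A\subset\{1,\ldots,N\}$ with $\sum_{n\in A}\frac1n\geq C(\log\log N)^4$, improving the bound $(\log N)^{4/5+o(1)}$ of Liu and Sawhney.
\end{abstract}

\maketitle

\section{Introduction}

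How large must a set of denominators be to guarantee a representation of $1$ as a sum of distinct unit fractions? Erd\H{o}s and Graham \cite{ErGr} conjectured that some class of any finite colouring of $\{2,3,\ldots\}$ suffices, and moreover that any set of positive density does. Croot \cite{Cr} settled the first conjecture. Bloom \cite{Bl} settled the second, assuming only that the upper density $\limsup_{N\to\infty}\abs{A\cap[1,N]}/N$ is positive.

\begin{theorem}[Bloom \cite{Bl}]\label{th-dens}
Every $A\subset\bbn$ of positive upper density has a finite subset $S$ with $\sum_{n\in S}\frac1n=1$.
\end{theorem}

We give a much shorter proof of this theorem, which uses nothing about primes beyond the estimates of Chebyshev and Mertens. The proposition behind it also gives the following quantitative statement.

\begin{theorem}\label{th-quant}
For some absolute constant $C>0$ and all $N\geq 3$, every $A\subset\{1,\ldots,N\}$ with
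\[\sum_{n\in A}\frac1n\geq C(\log\log N)^4\]
has a subset $S$ with $\sum_{n\in S}\frac1n=1$.
\end{theorem}

Write $\lambda(N)$ for the largest reciprocal sum of a set of integers in $[1,N]$ that contains no such $S$. Bloom proved $\lambda(N)\ll \log N\log\log\log N/\log\log N$. Liu and Sawhney \cite{LiSa} improved this to $\lambda(N)\leq(\log N)^{4/5+o(1)}$, the best earlier bound that we know of. Theorem~\ref{th-quant} and a construction of Pomerance (see \cite[Appendix A]{Bl}) together give
\[(\log\log N)^2\ll\lambda(N)\ll(\log\log N)^4.\]
This confirms the prediction in \cite{Bl} that $\lambda(N)\leq(\log N)^{o(1)}$.

\subsection*{Comparison to earlier methods}
Like \cite{Bl} and \cite{LiSa}, we use Croot's form of the circle method. A frequency $t$ is troublesome when most denominators have a multiple near $t$, and the difficulty is to show that these multiples coincide. Bloom works with one frequency and one prime power $q$ at a time. He enlarges $q$ to a well-chosen $qd_q$ having just one multiple $x_q$ near $t$, shows that $x_q$ has many prime factors, and compares the different $x_q$. Liu and Sawhney, whose proof is the simplest that we know of, keep this plan and streamline the comparison using the fundamental lemma of sieve theory.

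We instead partition the set once, before any frequency is considered, into \emph{stars} $\{dp:p\in P\}$, where $P$ is a set of primes. A star has both a large common divisor and many prime factors by definition. We then take the union of stars that maximises a single ratio. Maximality gives the two facts we need: each prime power that occurs at all occurs in many stars, and deleting a few stars cannot split the rest into nearly coprime parts. This replaces Lemmas 5--7 and Proposition 3 of \cite{Bl}.\footnote{Numbered statements in \cite{Bl} and \cite{LiSa} refer to the arXiv versions.} There is no construction of $d_q$ and no iterative pruning, and we need neither the fundamental lemma nor the divisor bound.

Several ingredients are borrowed. That nearby integers have few common prime factors is exploited in all of \cite{Cr,Bl,LiSa}. Assembling $1$ from copies of $1/k$ is Bloom's device, and the biased random subset and its major arc estimate follow Liu and Sawhney. The maximisation is modelled on Mader's proof \cite{Ma} that a graph of large average degree has a highly connected subgraph. Finally, \eqref{eq-aligned} and Lemma~\ref{lem-mean} have close relatives in Li's work \cite{Li} on a specially constructed set of semiprimes, which builds on work of Tang. There too one pays for all residues modulo the small primes, and compares frequencies with the same residues.

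\subsection*{Structure of the paper}
Section~\ref{sec-main} derives the two theorems, independently of each other, from Proposition~\ref{prop-main}. Section~\ref{sec-fourier} shows that a well-connected union of stars represents the fractions we want, and Section~\ref{sec-extremal} finds such a union. All exponents have been chosen for convenience.

\section{The main proposition}\label{sec-main}

Throughout, $p$ is a prime and $q>1$ is a prime power. We use the classical estimates (see \cite[Chapter XXII]{HW})
\[\sum_{q\leq X}\frac1q=\log\log X+c_0+o(1),\qquad\prod_{p\leq X}\brac{1-\frac1p}^{-1}\asymp\log X,\qquad\prod_{p\leq X}p\leq4^X,\]
the first two of which are due to Mertens. Given a large real number $N$, put
\[L=\log N\qquad\text{and}\qquad w=L^{20}.\]
For a set of integers $B\subset[1,N]$ let $[B]$ be its least common multiple, and let
\[R(B)=\sum_{n\in B}\frac1n\qquad\text{and}\qquad\sigma(B)=\sum_{q\mid[B]}\frac{1}{\max(q,w)}.\]
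A prime power dividing $[B]$ divides some element of $B$, so $\sigma(B)\leq2\log L$.

\begin{proposition}\label{prop-main}
Let $N$ exceed a suitable absolute constant, and let $H\geq w$. Suppose that $A\subset[N^{19/20},N]$ is a set of integers such that
\begin{enumerate}
\item $R(A)\geq1/L$,
\item each $n\in A$ has a prime factor in $[w,H]$, and
\item $q\leq n/H^{10}$ whenever $n\in A$ and $q\mid n$.
\end{enumerate}
Then there is $B\subset A$ with
\[R(B)\geq L^{-5}\qquad\text{and}\qquad R(B)\geq\frac{\sigma(B)}{8\log L}R(A)\]
such that, for every divisor $k$ of $[B]$ with $2/R(B)\leq k\leq L$, some $S\subset B$ has $R(S)=1/k$.
\end{proposition}

Informally, the share of $R(A)$ that $B$ retains is at least proportional to the share of the primes that it uses. In both applications we check that $B$ cannot be built from too few primes, and conclude that $R(B)$ is large.

\subsection{Proof of Theorem~\ref{th-dens}}
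Fix $\delta>0$ such that $\abs{A\cap[1,N]}\geq3\delta N$ for arbitrarily large $N$, and consider such an $N$. Let $H=\exp(\sqrt L)$ and $j=\lceil\frac13\log L\rceil$. Let $\nu(n)$ count the primes in $[w,H]$ that divide $n$, and let $\mu=\sum_{w\leq p\leq H}1/p\sim\frac12\log L$. Expanding the square gives Tur\'an's inequality
\[\sum_{n\leq N}(\nu(n)-\mu)^2\leq\mu N+O(H^2),\]
so only $o(N)$ integers $n\leq N$ have $\nu(n)<j$. By Mertens' estimate, only $o(N)$ are divisible by some $q>\delta N/H^{10}$. Remove both kinds from $A\cap(\delta N,N]$. At least $\delta N$ elements remain, with reciprocal sum at least $\delta$, and we apply Proposition~\ref{prop-main} to them to obtain $B$.

Every element of $B$ is divisible by $j$ distinct primes $p\geq w$, all of which divide $[B]$. Hence (compare \cite[Lemma 3]{Cr} and \cite[Lemma 4]{Bl})
\[L^{-5}\leq R(B)\leq\frac{\sigma(B)^j}{j!}\sum_{m\leq N}\frac1m\leq L^2\brac{\frac{e\sigma(B)}{j}}^j.\]
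Since $L^{7/j}\leq e^{21}$, this gives $\sigma(B)\gg\log L$. Thus $R(B)\geq c\delta$ for some absolute $c>0$, and so $\abs{B}\geq c\delta^2N$.

Let $y=2/(c\delta)$, and choose $z=z(\delta)$ with $\prod_{y\leq p\leq z}(1-1/p)<c\delta^2$. This product is the density of the integers with no prime factor in $[y,z]$, so for large $N$ some prime $k\in[y,z]$ divides an element of $B$. The proposition now gives $S\subset A\cap(\delta N,N]$ with $R(S)=1/k$.

Letting $N$ grow rapidly, we obtain infinitely many disjoint sets $S$ of this kind. Some $k\in[y,z]$ occurs infinitely often, and the union of $k$ of the corresponding sets has reciprocal sum $1$. \qed

\subsection{Proof of Theorem~\ref{th-quant}}
Let $N$ be large, and suppose that $A\subset[N^{19/20},N]$ has no subset with reciprocal sum $1$. We show that $R(A)\ll(\log L)^3$. This gives
\[\lambda(N)\leq\lambda(N^{19/20})+O\brac{(\log\log N)^3},\]
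and the theorem follows after $O(\log\log N)$ iterations.

The integers with all prime factors below $w$ have reciprocal sum $\ll\log w\ll\log L$. For any other $n\in A$, the least prime factor $p\geq w$ of $n$ lies in $[H^{1/2},H)$ for one of $O(\log L)$ values $H\in\{w^2,w^4,w^8,\ldots\}$. It therefore suffices to show that the set $A_H$ of elements with a given $H$ has $R(A_H)\ll(\log L)^2$.

An element of $A_H$ that violates condition (3) of Proposition~\ref{prop-main} has the form $qm$, where $m<H^{10}$ has no prime factor in $[w,H^{1/2})$. Such elements contribute at most
\[\sum_{q\leq N}\frac1q\prod_{p<w}\brac{1-\frac1p}^{-1}\prod_{H^{1/2}\leq p\leq H^{10}}\brac{1-\frac1p}^{-1}\ll(\log L)^2.\]
Suppose that the others contribute at least $8K(\log L)^2$, where $K$ is a large constant, and apply Proposition~\ref{prop-main} to them to obtain $B$. Each $n\in B$ is an integer with all prime factors below $w$, multiplied by a non-empty product of distinct prime powers $q\geq w$ dividing $[B]$. Therefore
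\[K\sigma(B)\log L\leq R(B)\ll\brac{e^{\sigma(B)}-1}\log L.\]
As $\sigma(B)>0$, this forces $\sigma(B)\geq1$ if $K$ is large enough. But then $R(B)\geq2$, and taking $k=1$ in the proposition gives a contradiction. \qed

\section{A Fourier analytic criterion}\label{sec-fourier}

From now on $N$ is large, $w\leq H\leq N^{1/10}$, and $\eta=L^{-3}$. A \emph{star} is a set
\[G=dP=\{dp:p\in P\}\subset[1,N],\]
where $d\in\bbn$ and $P$ is a set of primes in $[w,H]$ with $R(P)\geq2\eta$. Then $[G]=d[P]$, and $[P]>N$ because $\abs{P}\geq2\eta w=2L^{17}$. We say that $q$ \emph{occurs in} $G$ if $q\mid[G]$. A positive integer up to $N$ has at most $2L$ prime power divisors, so at most $2L+\abs{P}\leq H$ prime powers occur in any star.

\begin{proposition}\label{prop-fourier}
Let $B\subset[N^{19/20},N]$ satisfy $R(B)\geq L^{-5}$, and put $Q=[B]$. Suppose that $B$ is partitioned into stars in such a way that
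\begin{enumerate}
\item[(a)] every $q\mid Q$ occurs in at least $H^7$ of the stars, and
\item[(b)] if at most $H^7$ stars are deleted, and the others are grouped into disjoint non-empty unions $B_1,\ldots,B_m$ with $\gcd([B_i],[B_j])\leq N$ for $i\neq j$, then $m=1$ and $R(B_1)\geq R(B)/2$.
\end{enumerate}
Then for every $k\mid Q$ with $2/R(B)\leq k\leq L$, some $S\subset B$ has $R(S)=1/k$.
\end{proposition}

We keep these hypotheses for the rest of the section. Write $\norm{x}$ for the distance from $x$ to the nearest integer. The Fourier transform that we need is controlled by
\[E(t)=\sum_{n\in B}\norm{t/n}^2\qquad(t\in\bbr),\]
which has period $Q$. Call a star $G=dP$ \emph{aligned with} $t$ if some multiple $x$ of $[G]$ satisfies $\abs{x-t}<d/2$. If $\norm{t/n}<1/(2H)$ for all $n\in G$, then each $n\in G$ has a multiple in $(t-d/2,t+d/2)$. This interval contains at most one multiple of $d$, so these multiples coincide and $G$ is aligned with $t$. Consequently
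\begin{equation}\label{eq-aligned}
\text{all but at most $4H^2E(t)$ of the stars are aligned with $t$.}
\end{equation}
We use this twice: to show that $E$ is large away from the multiples of $Q$, and to bound the measure of its sublevel sets.

\begin{lemma}\label{lem-point}
If $E(t)\leq H^2$ then $t$ is within $N^{5/8}$ of a multiple of $Q$.
\end{lemma}
\begin{proof}
Delete the stars that are not aligned with $t$, of which there are at most $4H^4<H^7$. Group the others into $B_1,\ldots,B_m$ according to the value of $x$, and call these values $x_1,\ldots,x_m$. Since $[B_i]\mid x_i$, we have $\gcd([B_i],[B_j])\leq\abs{x_i-x_j}\leq N$ for $i\neq j$. So $m=1$ by (b). By (a), every $q\mid Q$ occurs in an aligned star, whence $Q\mid x_1$. Finally, $\norm{t/n}=\abs{t-x_1}/n$ for $n\in B_1$, and so
\[N^{1/5}\geq H^2\geq(t-x_1)^2\frac{R(B_1)}{N}\geq\frac{(t-x_1)^2}{2L^5N}.\]
Thus $\abs{t-x_1}\leq N^{3/5+o(1)}\leq N^{5/8}$.
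\end{proof}

\begin{lemma}\label{lem-mean}
For any $y\geq0$, the set $T=\{t\in\bbr/Q\bbz:E(t)\leq y\}$ has Lebesgue measure at most $4^He^{y/H}$.
\end{lemma}
\begin{proof}
Let $D\leq4^H$ be the product of the primes $p\leq H$ that divide $Q$. It suffices to show that $T$ meets each coset of $D\bbz/Q\bbz$ in at most $e^{y/H}$ points. So fix $t\in T$, and let $u$ be a multiple of $D$ with $t+u\in T$.

By \eqref{eq-aligned}, with at most $8H^2y$ exceptions, each star $G=dP$ is aligned with both $t$ and $t+u$. Let $x$ and $x'$ be the corresponding multiples of $[G]$. The integer $x'-x-u$ is divisible by $[P]>N$ and has absolute value less than $d\leq N$. It is therefore zero, and so $[G]\mid u$.

Let $J$ be the number of prime powers that divide $Q$ but not $u$. These occur only in exceptional stars. Counting their occurrences using (a) gives $JH^7\leq8H^2y\cdot H$, that is, $J\leq8y/H^4$. The denominator of $u/Q$ in lowest terms is a product of $J$ primes up to $N$, counted with multiplicity, so it is at most $Y=N^{8y/H^4}$. This leaves at most $Y^2\leq e^{y/H}$ possibilities for $u/Q$ modulo $1$, as required.
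\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-fourier}]
Let $\theta=1/(kR(B))$. Since $R(B)\leq L$, we have $L^{-2}\leq\theta\leq1/2$. Form $S$ by including each $n\in B$ independently with probability $\theta$. Then $R(S)-1/k$ is always a multiple of $1/Q$. Writing $e(x)=e^{2\pi ix}$, orthogonality gives
\[Q\cdot\mathbb{P}\brac{R(S)=1/k}=\int_{-Q/2}^{Q/2}F(t)\,dt,\]
where
\[F(t)=\mathbb{E}\,e\brac{t(R(S)-1/k)}=\prod_{n\in B}f(t/n),\qquad f(x)=e(-\theta x)\brac{1-\theta+\theta e(x)}.\]
We show that the integral is positive. Note that $Q>N$.

Suppose first that $\abs{t}\leq N^{5/8}$. Since $f(x)=1-2\pi^2\theta(1-\theta)x^2+O(\abs{x}^3)$, the argument of $F(t)$ is
\[\ll\sum_{n\geq N^{19/20}}\abs{t/n}^3\ll N^{15/8-19/10}=o(1),\]
so $F(t)$ has positive real part. The same expansion gives $F(t)=1+o(1)$ for $\abs{t}\leq1$. This range therefore contributes at least $1$ to the real part of the integral.

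For the remaining $t$ we have $E(t)>H^2$, by Lemma~\ref{lem-point}. Moreover
\[\abs{f(x)}^2=1-4\theta(1-\theta)\sin^2(\pi x)\leq1-8\theta\norm{x}^2,\]
so that $\abs{F(t)}\leq\exp(-E(t)/L^2)$. Split this range according to the integer $j=\lceil E(t)\rceil$. By Lemma~\ref{lem-mean}, its contribution is at most
\[\sum_{j>H^2}4^H\exp\brac{\frac jH-\frac{j-1}{L^2}}\ll L^24^H\exp\brac{-\frac{H^2}{2L^2}}\]
in absolute value. Since $H\geq L^{20}$, this is $o(1)$.
\end{proof}

\section{An extremal argument}\label{sec-extremal}

We find $B$ by maximising $R(B)/(\sigma(B)-\eta)$ over unions of stars. A rarely occurring prime power could be removed to increase this ratio, which leads to (a). If $B$ split into nearly coprime parts then $\sigma$ would be almost additive, while $\eta$ would be subtracted once for each part. Some part would then have a larger ratio, which leads to (b).

\begin{proof}[Proof of Proposition~\ref{prop-main}]
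Conditions (1) and (3) imply $H\leq N^{1/10}$. For each $n\in A$ choose a prime factor $p\in[w,H]$, and partition $A$ according to the value of $d=n/p$. Each class has the form $dP$. Those that are not stars have total reciprocal sum at most $2\eta\sum_{d\leq N}1/d\leq R(A)/2$, and we discard them. In what follows, `star' means one of the remaining classes. If $q$ occurs in a star $G=dP$, then $q$ divides some $dp\in A$, so $d\geq qH^9$ by (3). Hence
\begin{equation}\label{eq-light}
R(G)=\frac{R(P)}{d}\leq\frac{L}{qH^9}\qquad\text{whenever $q$ occurs in $G$.}
\end{equation}

Every non-empty union $U$ of stars has $\sigma(U)\geq2\eta$. Let $\rho$ be the maximum of $R(U)/(\sigma(U)-\eta)$ over such $U$, and let $B$ attain it. Thus
\begin{equation}\label{eq-max}
R(U)\leq\rho\brac{\sigma(U)-\eta},\qquad\text{with equality for }U=B.
\end{equation}
Taking $U$ to be the union of all the stars shows that $\rho\geq R(A)/(4\log L)\geq L^{-2}$. Both lower bounds for $R(B)$ now follow from
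\[R(B)\geq\tfrac12\rho\sigma(B)\geq\rho\eta\geq L^{-5}.\]
It remains to check conditions (a) and (b) of Proposition~\ref{prop-fourier}.

For (a), let $q\mid[B]$, and let $U$ be the union of the stars of $B$ in which $q$ does not occur. If $U$ is non-empty, then \eqref{eq-max} gives
\[R(B\setminus U)\geq\rho\brac{\sigma(B)-\sigma(U)}\geq\frac{\rho}{qw}.\]
The final bound also holds if $U$ is empty, since $R(B)\geq\rho\eta$. By \eqref{eq-light}, the number of stars in $B\setminus U$ is therefore at least $\rho H^9/(wL)\geq H^9/(wL^3)\geq H^7$.

For (b), the deleted stars have total reciprocal sum at most $L/H^2<\rho\eta/2$, again by \eqref{eq-light}. Hence
\[\sum_{i\leq m}R(B_i)>R(B)-\tfrac12\rho\eta\geq\tfrac12R(B).\]
In particular $m\geq1$, and we need only show that $m<2$. Applying \eqref{eq-max} to both sides of the first inequality gives
\begin{equation}\label{eq-lower}
\sum_{i\leq m}\sigma(B_i)>\sigma(B)+\brac{m-\tfrac32}\eta.
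\end{equation}
On the other hand, any two of the $[B_i]$ have greatest common divisor at most $N$. They therefore share at most $2L$ prime powers, each of weight at most $1/w$ in $\sigma$. For any integer $r\leq\min(m,L^4)$, inclusion--exclusion now gives
\begin{equation}\label{eq-upper}
\sum_{i\leq r}\sigma(B_i)\leq\sigma(B)+\binom r2\frac{2L}{w}\leq\sigma(B)+\tfrac12\eta.
\end{equation}
This cannot hold with $r=\lfloor L^4\rfloor$, since the left-hand side would be at least $2\eta r>L$, whereas $\sigma(B)\leq2\log L$. So $m<L^4$, and we may take $r=m$. Comparing \eqref{eq-lower} with \eqref{eq-upper} gives $m<2$, which completes the proof.
\end{proof}

\begin{thebibliography}{9}

\bibitem{Bl}
T. F. Bloom, \emph{On a density conjecture about unit fractions} (with an appendix by T. F. Bloom and B. Mehta), J. Eur. Math. Soc. \textbf{27} (2025), 4563--4589; arXiv:2112.03726.

\bibitem{Cr}
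E. S. Croot III, \emph{On a coloring conjecture about unit fractions}, Ann. of Math. (2) \textbf{157} (2003), 545--556.

\bibitem{ErGr}
P. Erd\H{o}s and R. L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monographies de L'Enseignement Math\'ematique \textbf{28}, Geneva, 1980.

\bibitem{HW}
G. H. Hardy and E. M. Wright, \emph{An introduction to the theory of numbers}, 6th ed., Oxford University Press, 2008.

\bibitem{Li}
S. Li, \emph{Unit fractions with semiprime denominators: an elementary proof of Erd\H{o}s Problem \#306}, arXiv:2609.32140.

\bibitem{LiSa}
Y. P. Liu and M. Sawhney, \emph{On further questions regarding unit fractions}, Int. Math. Res. Not. (2026), no.~2, rnaf382; arXiv:2404.07113.

\bibitem{Ma}
W. Mader, \emph{Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte}, Abh. Math. Sem. Univ. Hamburg \textbf{37} (1972), 86--97.

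\end{thebibliography}

\end{document}
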